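\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}

\title[Global solutions of the periodic obstacle problem]{Global solutions and microscopic free boundaries in the periodic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
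We consider the obstacle problem for a divergence form operator with periodic, measurable coefficients. We prove that, in harmonic coordinates, every solution is within a bounded distance of a solution of the classical obstacle problem, and conversely. The bound is independent of the size of the domain, and the free boundary may be singular. This yields a classification of all global solutions. It also identifies the free boundary at the scale of the period near large scale regular points, and answers a question of Aleksanyan and Kuusi about uniform regularity.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $a$ be a symmetric, measurable matrix field on $\R^n$ which is periodic with respect to a lattice $\Lat$ and satisfies
\[
\lambda I\le a\le \lambda^{-1}I
\]
for some $\lambda\in(0,1]$. Write $L=\nabla\cdot(a\nabla)$ and consider continuous weak solutions of the obstacle problem
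\begin{equation}\label{OP}
Lu=\one_{\{u>0\}},\qquad u\ge0 .
\end{equation}
The contact set is $\Lambda(u):=\{u=0\}$ and the free boundary is $\Gamma(u):=\partial\{u>0\}$, both relative to the domain of $u$. A solution on all of $\R^n$ is called \emph{global}. If $u$ solves \eqref{OP} in a ball of radius $1/\ep$, then $u_\ep(x)=\ep^2u(x/\ep)$ solves the problem with coefficients $a(x/\ep)$ in a unit ball. After a linear change of variables the homogenized matrix of $a$ is the identity, and the homogenized problem is
\begin{equation}\label{hOP}
\Delta\ub=\one_{\{\ub>0\}},\qquad \ub\ge0 .
\end{equation}
Its half-space solutions are $h_{e,s}(x):=\frac12(x\cdot e-s)_+^2$, where $|e|=1$ and $s\in\R$. We write $h_e:=h_{e,0}$.

The free boundary estimates of Abedin and Feldman \cite{AF} for rough obstacles, and of Aleksanyan and Kuusi \cite{AK} for \eqref{OP}, concern regular points and scales above a minimal one. Two questions remain. First, what do solutions look like when no regularity is assumed, and in particular what are the global solutions? Second, what does the free boundary look like at the scale of the period? We answer both questions for \eqref{OP}.

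\begin{definition}
The \emph{harmonic coordinates} of $L$ are $X(x):=x+\chi(x)$, where the corrector $\chi:\R^n\to\R^n$ is periodic, has mean zero, and is determined by $LX=0$.
\end{definition}

The corrector is bounded and continuous. Unless we say otherwise, constants $C$ and $c$ depend only on $n$ and $a$. Our main result is the following.

\begin{theorem}\label{t.main}
There is $C\ge1$ such that the following holds for all $R\ge C$.
\begin{enumerate}[label=(\roman*)]
\item If $u$ solves \eqref{OP} in $B_{8R}$ and $u(0)\le R^2$, then there is a solution $\ub$ of \eqref{hOP} in $B_{2R}$ such that
\begin{equation}\label{shadow}
|u-\ub\circ X|\le C\quad\text{in }B_R .
\end{equation}
\item If $\ub$ solves \eqref{hOP} in $B_{8R}$ and $\ub(0)\le R^2$, then there is a solution $u$ of \eqref{OP} in $B_{2R}$ such that \eqref{shadow} holds.
\end{enumerate}
In both cases $|\sqrt u-\sqrt{\ub}|\le C$ in $B_R$, and
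\[
|(\Lambda(u)\triangle\Lambda(\ub))\cap B_{R/2}|+|(\Gamma(u)+B_1)\cap B_{R/2}|\le CR^{n-1}.
\]
\end{theorem}

In macroscopic variables the error in \eqref{shadow} is $C\ep^2$, which is the size of the second order corrector. The last estimate says that every free boundary is locally covered by $C\ep^{1-n}$ balls of radius $\ep$. The function $\ub$ is selected by the proof, and it is not in general the solution with the same boundary values as $u$. Since $C$ does not depend on $R$, we may let $R\to\infty$.

\begin{theorem}\label{t.global}
The global solutions of \eqref{OP} are described as follows.
\begin{enumerate}[label=(\roman*)]
\item For each global solution $u$ of \eqref{OP} there is a global solution $\ub$ of \eqref{hOP} with $|u-\ub\circ X|\le C$ in $\R^n$. Each global solution $\ub$ of \eqref{hOP} arises in this way.
\item Given $\ub$, the global solutions $u$ for which $u-\ub\circ X$ is bounded are totally ordered. In the supremum distance they form a set isometric to a closed interval of $\R$, which may be a point or unbounded.
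\item If $u\not\equiv0$ is global and $\Lambda(u)$ contains a ball of radius $C$, then the Hausdorff distances $d_H(\Lambda(u),\cC)$ and $d_H(\Gamma(u),\partial\cC)$ are finite, where $\cC$ is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\item For each $(e,s)$ there is exactly one global solution $U_{e,s}$ such that $U_{e,s}-h_{e,s}\circ X$ is bounded. It is continuous in $(e,s)$ and non-increasing in $s$, and $U_{e,s}(\cdot+k)=U_{e,s-k\cdot e}$ for $k\in\Lat$. Every global solution $u\not\equiv0$ with $\limsup_{R\to\infty}R^{-n}|\Lambda(u)\cap B_R|>0$ is one of the $U_{e,s}$.
\end{enumerate}
\end{theorem}

We call the $U_{e,s}$ \emph{plane-like solutions}. They give the microscopic profile of any solution near a large scale regular point $y$. As in \cite{AK}, such a point is defined by a density condition:
\begin{equation}\label{reg}
u\text{ solves \eqref{OP} in }B_{MR}(y),\quad y\in\Gamma(u),\quad R\ge M^2,\quad |\Lambda(u)\cap B_R(y)|\ge\delta R^n .
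\end{equation}

\begin{theorem}\label{t.local}
There is $\gamma>0$ such that for each $\delta>0$ there are $M$ and $C$, depending also on $\delta$, with the following property. If \eqref{reg} holds, then there is an analytic hypersurface $\Sigma$, with curvature at most $C/R$, such that in $B_{R/M}(y)$ each of $\Gamma(u)$ and $\Sigma$ lies within distance $C$ of the other. Moreover, for each $x_0\in\Gamma(u)\cap B_{R/M}(y)$ there are $e$ and $s$ with $|x_0\cdot e-s|\le C$ and
\[
\sup_{B_r(x_0)}|u-U_{e,s}|\le C\,(r^3/R)^{\gamma}\qquad\text{for }1\le r\le R^{1/3}.
\]
\end{theorem}

No Diophantine condition on $e$ is needed. Aleksanyan and Kuusi \cite[Section 1.2]{AK} ask whether, for regular periodic $a$, large scale regularity of the free boundary implies uniform regularity down to scale zero. They also ask for conditions under which it does. For continuous $a$, we call $x\in\Gamma(u)$ \emph{regular} if $r^{-2}u(x+r\,\cdot)$ converges, along some sequence $r\to0$, to a half-space solution for the constant matrix $a(x)$. Otherwise $x$ is \emph{singular}.

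\begin{theorem}\label{t.uniform}
Let $a$ be Lipschitz. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item For each $\delta>0$ there are $M,\rho>0$ such that, whenever \eqref{reg} holds and $x_0\in\Gamma(u)\cap B_{R/M}(y)$, the set $\Lambda(u)\cap B_\rho(x_0)$ is the region below a $C^{1,1/5}$ graph of norm at most $1/\rho$.
\item No plane-like solution has a singular point.
\end{enumerate}
They hold if $\|a-I\|_\infty$ is less than a dimensional constant, and they hold if $a$ is smooth and depends on only one variable. They fail if, in some linear coordinates in which $\Lat=\Z^n$,
\begin{equation}\label{inclusion}
\tfrac12I\le a\le2I\ \text{ outside }\Z^n+B_{1/4},\qquad a\le\kappa I\ \text{ in }B_{1/8},
\end{equation}
where $\kappa=\kappa(n)>0$ is small. In that case, for every $e$, some $U_{e,s}$ has a singular point. Moreover, under \eqref{reg} with $R$ large, $\Lambda(u)$ has at least $c(\delta,a)R^{n-1}$ components in $B_R(y)$.
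\end{theorem}

Thus uniform regularity fails on an open set of smooth coefficients which includes scalar ones, but it holds for laminates of arbitrary contrast.

The proof of Theorem \ref{t.main} keeps the contact measure $\one_{\Lambda(u)}$, up to a bounded displacement, and exchanges the Green's function of $L$ for that of $\Delta$. This preserves the sign of the measure, which is what the comparison principle needs. The error is a singular integral of $\one_{\Lambda(u)}$ with an even kernel. For a general set it would be of order $\log R$, and no statement about global solutions would follow. We show that it is bounded for contact sets. The reason is a uniform Dini estimate, Theorem \ref{t.dini}, which holds at regular and singular points alike.

\begin{remark}
Let $f$ be bounded and periodic with mean one, and let $\psi$ be bounded and continuous. Then Theorem \ref{t.main}(i) and the first assertion of Theorem \ref{t.global}(i) also hold for solutions of $\min\{f-Lu,\,u-\psi\}=0$, with $C$ depending on $f$ and $\psi$. To see this, subtract from $u$ a periodic solution of $Lg=f-1$ and apply Lemma \ref{l.near}. This includes the rough obstacles of \cite{AF} with amplitude $\ep^2$ over a paraboloid. We do not treat the other problem raised in \cite{AF}, that of an obstacle which is not compatible with the operator.
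\end{remark}

\subsection{Literature}
Convergence of contact sets under homogenization was studied by Codegone and Rodrigues \cite{CR}, and by Kim and Mellet \cite{KM} in connection with the Hele-Shaw flow. Abedin and Feldman \cite{AF} obtained a rate for the Laplacian with an oscillatory obstacle, assuming that the limiting free boundary is regular. Lemma \ref{l.near} is the comparison argument behind their $L^\infty$ estimate. When $a=I$, that argument alone gives the bound described in the remark above. The difficulty here comes from the operator.

The closest work is \cite{AK}. It proves large scale $C^{1,1}$ estimates, and large scale flatness near regular points, in both periodic and random media. Lemma \ref{l.decay} is a version of its flatness theorem. For large scale regularity in Bernoulli type problems see \cite{Feldman,AF2}.

Liouville theorems in periodic media go back to Avellaneda and Lin \cite{AL} and Moser and Struwe \cite{MS}. Caffarelli and Li \cite{CL} treated the Monge--Amp\`ere equation, and Caffarelli and de la Llave \cite{CdlL} constructed plane-like minimal surfaces. The classification of global solutions of \eqref{hOP} was completed by Eberle, Figalli and Weiss \cite{EFW}, and Theorem \ref{t.global}(iii) depends on their result. We do not know of an earlier classification for \eqref{OP}.

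Our expansion of the Green's function follows the spectral method of Zhikov \cite{Zhikov}. The cancellation of even kernels on half-spaces is familiar from vortex patches \cite{BC,MOV}. At scales where the contact set is thin, we follow the projection of $u$ onto quadratic harmonic polynomials, as Andersson, Shahgholian and Weiss \cite{ASW} did for the unstable obstacle problem. The resulting inequality is related to Monneau's monotonicity formula \cite{Monneau}.

\section{Correctors and the Green's Function}

In this section we expand the Green's function of $L$ up to an integrable remainder. Let $Q$ be a period cell centered at the origin. Since $X$ is continuous and $X-\mathrm{id}$ is bounded, Brouwer's theorem shows that $X$ is onto.

We will need a particular solution of $LP=1$. The function $L(|X|^2/2n)=\frac1n\sum_i a\nabla X_i\cdot\nabla X_i$ is periodic. Its mean is one, because the homogenized matrix is $I$. Hence there is a periodic $g\in H^1_{\rm loc}$ such that
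\begin{equation}\label{P}
P:=\tfrac1{2n}|X|^2+g\quad\text{solves}\quad LP=1 .
\end{equation}
By De Giorgi's theorem $P$ is continuous, so $g$ is bounded.

Let $p_t(x,y)$ be the heat kernel of $L$. It satisfies Aronson's bound $0\le p_t\le Ct^{-n/2}e^{-c|x-y|^2/t}$ \cite{Aronson}. Define
\[
G(x,y):=\int_0^\infty\big(p_t(x,y)-b(t)\big)\,dt,
\]
where $b=0$ if $n\ge3$ and $b(t)=(4\pi t)^{-1}\one_{\{t>1\}}$ if $n=2$. Convergence for $n=2$ follows from \eqref{low} below. Then $G$ is a fundamental solution of $-L$, and $\int_{B_r(x)}|G(x,y)|\,dy\le C(r)$. Let $\Phi(x-y)$ be the same kernel for the Laplacian.

\begin{definition}
An \emph{admissible kernel} is a finite sum $K(x,y)=\sum_j g_j(x)\tilde g_j(y)K_j(x-y)$. Here $g_j$ and $\tilde g_j$ are bounded and periodic, and each $K_j$ is smooth away from $0$, even, homogeneous of degree $-n$, and has mean zero on the unit sphere.
\end{definition}

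\begin{theorem}\label{t.green}
There is an admissible kernel $K$ such that, for $|x-y|\ge C$,
\begin{equation}\label{green1}
G(x,y)=\Phi\big(X(x)-X(y)\big)+K(x,y)+O(|x-y|^{-n-1}).
\end{equation}
There is also an admissible kernel $\tilde K$ such that, for $|x-z|\ge C$,
\begin{equation}\label{green2}
\tilde G(x,z):=\frac1{|Q|}\int_{z+Q}G(x,y)\,dy=\Phi\big(X(x)-z\big)+\tilde K(x,z)+O(|x-z|^{-n-1}).
\end{equation}
\end{theorem}

\begin{proof}
We recall some facts from Floquet theory \cite{Zhikov,CV}. Let $L_\xi=e^{-i\xi\cdot x}Le^{i\xi\cdot x}$ act on periodic functions, and let $k_t(\xi;x,y)$ be the kernel of $e^{tL_\xi}$ with respect to the normalized measure on $Q$. Then
\[
p_t(x,y)=(2\pi)^{-n}\int e^{i\xi\cdot(x-y)}k_t(\xi;x,y)\,d\xi ,
\]
where the integral is over the Brillouin zone. On this zone the lowest eigenvalue of $-L_\xi$ satisfies $\lambda_1(\xi)\ge c|\xi|^2$. For small $\xi$ it is simple, and the rest of the spectrum lies above $c$. Near $\xi=0$, both $\lambda_1$ and its normalized eigenfunction $\phi(\xi,\cdot)$ of positive mean are analytic. The function $\lambda_1$ is even, and
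\[
\lambda_1(\xi)=|\xi|^2+\ell(\xi)+O(|\xi|^6),\qquad \phi(\xi,x)=1+i\xi\cdot\chi(x)+O(|\xi|^2),
\]
where $\ell$ is a quartic form.

By Aronson's bound, $e^{L_\xi/2}$ maps $L^1(Q)$ to $L^\infty(Q)$, uniformly for bounded complex $\xi$. This has two consequences. First, $\phi$ is analytic with values in $L^\infty$, so
\[
\phi(\xi,x)=e^{i\xi\cdot\chi(x)}\big(1+q(x,\xi)+O(|\xi|^3)\big),
\]
where $q$ is a quadratic form in $\xi$ with bounded periodic coefficients. Second, if $\zeta$ is a smooth cutoff with small support which equals one near $0$, then for $t\ge1$
\begin{equation}\label{low}
|p_t-p^0_t|\le Ce^{-ct},\qquad p^0_t(x,y):=(2\pi)^{-n}\int\zeta(\xi)\, e^{i\xi\cdot(x-y)-t\lambda_1(\xi)}\phi(\xi,x)\overline{\phi(\xi,y)}\,d\xi .
\end{equation}

Let $\rho=|x-y|$. Derivatives of order $N$ of $e^{-t\lambda_1}$ are bounded by $C_N(1+t)^{N/2}$, so integration by parts gives $|p^0_t|\le C_N(1+t)^{N/2}\rho^{-N}$. We use this and Aronson's bound for $t\le\rho$, and \eqref{low} for $t\ge\rho$, to obtain
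\[
\int_0^\infty|p_t-p_t^0|\,dt\le C\rho^{-n-1}.
\]
The same holds for the heat kernel of the Laplacian, evaluated at $z=X(x)-X(y)$. Subtracting the two and integrating in $t$,
\[
G(x,y)-\Phi(z)=(2\pi)^{-n}\int\zeta\, e^{i\xi\cdot z}\bigg(\frac{q(x,\xi)+\overline{q(y,\xi)}}{|\xi|^2}-\frac{\ell(\xi)}{|\xi|^4}+m(x,y,\xi)\bigg)d\xi+O(\rho^{-n-1}),
\]
where $|\partial_\xi^\alpha m|\le C_\alpha|\xi|^{1-|\alpha|}$. By a dyadic decomposition in $\xi$, the term $m$ contributes $O(|z|^{-n-1})$.

The other terms are even and homogeneous of degree zero in $\xi$. Away from the origin, the inverse Fourier transform of such a function is even, homogeneous of degree $-n$, and has mean zero on spheres. The cutoff $\zeta$ changes it by a rapidly decaying function. Since $z=x-y+O(1)$, taking real parts gives \eqref{green1}.

For \eqref{green2}, we average \eqref{green1} over $y\in z+Q$ and expand $\Phi$ to second order at $X(x)-z$. The first order term vanishes, because the mean of $X$ over $z+Q$ is $z$. The second order term is the product of $\frac12D^2\Phi$ with the mean of $(X-z)\otimes(X-z)$ over $z+Q$. This mean is periodic in $z$, so the term is admissible up to $O(|x-z|^{-n-1})$. So is the average of $K$.
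\end{proof}

To integrate admissible kernels over a set, we measure how far the set is from a half-space at each scale.

\begin{definition}
For a measurable set $\Lambda$, let
\[
\beta(x,r):=\inf_H\,r^{-n}|(\Lambda\triangle H)\cap B_r(x)|,\qquad \cB(x,R):=\sum_{1\le2^j\le R}\beta(x,2^j),
\]
where $H$ ranges over $\emptyset$, $\R^n$, and the half-spaces with $x\in\partial H$.
\end{definition}

\begin{lemma}\label{l.cancel}
If $K$ is admissible, then
\[
\Big|\int_{\Lambda\cap(B_R(x)\setminus B_1(x))}K(x,y)\,dy\Big|\le C_K\big(1+\cB(x,R)\big).
\]
\end{lemma}

\begin{proof}
Consider the annulus $B_r(x)\setminus B_{r/2}(x)$. Replacing $\Lambda$ by the best $H$ changes the integral over it by at most $C\beta(x,r)$. Replacing each $\tilde g_j$ by its mean then changes it by at most $C/r$. What remains is zero, since $K_j$ is even and has mean zero on spheres. Now sum over dyadic $r$.
\end{proof}

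\section{$L^\infty$ Estimates for the Obstacle Solutions}

Here we prove Theorem \ref{t.main} with an error that depends on $\cB$. None of our constants changes when $a$ is translated, so any point may serve as the origin.

We use the following basic facts from \cite{BH}. The Dirichlet problem for \eqref{OP} in a ball is well posed. Locally bounded families of solutions are precompact, and their limits are solutions. If $u$ is a solution in $B_{2r}(x)$, then
\begin{align}
\sup_{B_r(x)}u&\le C\big(u(x)+r^2\big),\label{growth}\\
\sup_{B_r(x)}u&\ge cr^2\qquad\text{if }x\in\overline{\{u>0\}},\label{nondeg}
\end{align}
with constants depending only on $n$ and $\lambda$. Finally, for two solutions, $(u_1-u_2)_+$ is a subsolution of $L$. All of this applies in particular to \eqref{hOP}.

\begin{lemma}\label{l.near}
Let $B$ be a ball, $w\in H^1(B)\cap C(\overline B)$ and $E\ge0$. Suppose that $w\ge-E$ and $Lw\le1$ in $B$, and that $Lw=1$ in $\{w>E\}$. Then the solution $u$ of \eqref{OP} with boundary values $w+E$ satisfies $|u-w|\le E$.
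\end{lemma}

\begin{proof}
In $\{u>w+E\}$ we have $u>0$, so $Lu=1\ge Lw$. In $\{w-E>u\}$ we have $Lw=1\ge Lu$. Both sets are empty by the maximum principle.
\end{proof}

\begin{lemma}\label{l.rep}
Let $R\ge C$, and let $u$ solve \eqref{OP} in $B_{8R}$ with $u(0)\le R^2$. There are a constant $c_0$ and a signed measure $\nu'$ on $\partial B_{4R}\cup\partial B_{5R}$, of total variation at most $CR^n$, such that
\[
u(x)=P(x)+c_0+\int G(x,y)\,d\nu(y)\ \text{ in }B_{4R},\qquad \nu:=\one_{\Lambda(u)\cap B_{4R}}\,dy+\nu' .
\]
\end{lemma}

\begin{proof}
By \eqref{growth} we can choose $c_0$ so that $v:=u-P-c_0$ satisfies $0\le v\le CR^2$ in $B_{5R}$. Note that $-Lv=\one_{\Lambda(u)}$. Let $\tilde v$ be the continuous function which equals $v$ in $B_{4R}$, vanishes outside $B_{5R}$, and is $L$-harmonic in between.

Then $\tilde v\le v$ in $B_{5R}$, so $\tilde v$ is a supersolution there. The mass of $\nu:=-L\tilde v$ in $B_{5R}$ is at most $\sup v$ times the capacity of $\overline B_{4R}$ in $B_{5R}$, hence at most $CR^n$. On $\partial B_{5R}$ the measure $\nu$ is non-positive, and the total mass of $\nu$ is zero. This bounds $\nu'$. Since $\tilde v$ has compact support, it is the potential of $\nu$.
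\end{proof}

\begin{proposition}\label{p.transfer}
In each of the two cases of Theorem \ref{t.main}, let $E:=1+\sup_{x\in B_{3R}}\cB(x,R)$, computed for the contact set of the given solution. Then there is a solution of the other problem in $B_{2R}$, bounded by $CR^2$, such that
\[
|u-\ub\circ X|\le CE\quad\text{and}\quad|\sqrt u-\sqrt{\ub}|\le C\sqrt E\qquad\text{in }B_R .
\]
\end{proposition}

\begin{proof}
\emph{Case 1: $u$ is given.} Let $\eta=|B_1|^{-1}\one_{B_1}$. Then $\Phi*\eta$ is continuous and equals $\Phi$ outside $B_1$. With $c_0$ and $\nu$ from Lemma \ref{l.rep}, set
\[
w(z):=\tfrac1{2n}|z|^2+c_0+\int(\Phi*\eta)\big(z-X(y)\big)\,d\nu(y).
\]
For $x\in B_{3R}$, by \eqref{P},
\[
u(x)-w(X(x))=g(x)+\int\Big(G(x,y)-(\Phi*\eta)\big(X(x)-X(y)\big)\Big)\,d\nu(y).
\]
The region $|y-x|\le C$ contributes at most $C$. In the region $|y-x|\ge R$ the integrand is $O(R^{-n})$ by \eqref{green1}, and $\nu$ has total variation at most $CR^n$. In the remaining region $\nu=\one_{\Lambda(u)}\,dy$, and we use \eqref{green1} and Lemma \ref{l.cancel}. We conclude that
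\[
|u-w\circ X|\le CE\quad\text{in }B_{3R}.
\]

Since $X$ is onto and moves points by at most $C$, it follows that $-CE\le w\le CR^2$ in $B_{2R}$. In this ball $1-\Delta w$ is non-negative and is supported within distance $C$ of $\Lambda(u)$. On that support $w\le CE$, by \eqref{growth}. Lemma \ref{l.near}, for the Laplacian, gives a solution $\ub$ in $B_{2R}$ with $|\ub-w|\le CE$.

\emph{Case 2: $\ub$ is given.} Apply Lemma \ref{l.rep} for the Laplacian to obtain $c_0$ and $\nu$, and set
\[
w(x):=P(x)+c_0+\int\tilde G(x,z)\,d\nu(z).
\]
The same three estimates, with \eqref{green2} in place of \eqref{green1}, give $|w-\ub\circ X|\le CE$ in $B_{3R}$. In $B_{2R}$ we have $1-Lw=|Q|^{-1}\one_Q*\one_{\Lambda(\ub)}$. This is non-negative and is supported where $\ub\circ X\le C$. Lemma \ref{l.near} gives $u$.

In both cases $0\le\ub\le CR^2$ in $B_{2R}$. The $C^{1,1}$ estimate for \eqref{hOP} then gives $|\nabla\sqrt{\ub}|\le C$ in $B_{3R/2}$, and the bound on $\sqrt u-\sqrt{\ub}$ follows.
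\end{proof}

Trivially $E\le C\log R$. We therefore already have the following weak estimate, which is all that the next section uses. If $u$ solves \eqref{OP} in $B_{8r}$, $0\in\Gamma(u)$ and $r\ge C$, then there is a solution $\ub\le Cr^2$ of \eqref{hOP} with
\begin{equation}\label{weak}
|\sqrt u-\sqrt{\ub}|\le C\sqrt r\quad\text{in }B_r .
\end{equation}

\section{Dini Estimate for the Contact Set}

The purpose of this section is to bound $\cB$, which completes the proof of Theorem \ref{t.main}.

\begin{theorem}\label{t.dini}
If $u$ solves \eqref{OP} in $B_R(x)$, then its contact set satisfies $\cB(x,R)\le C$.
\end{theorem}

We rely on three properties of solutions $\ub$ of \eqref{hOP}. They are due to Caffarelli \cite{Caf81,Caf98}, with the higher regularity from \cite{KN}; see also \cite{PSU}.

\begin{enumerate}[label=(\Roman*)]
\item\label{c.measure} Measure estimate: if $\ub\le Nr^2$ in $B_r$, then the sets $\{0<\ub\le t^2\}$ and $\Gamma(\ub)+B_t$ meet $B_{3r/4}$ in measure at most $C(n,N)\,t\,r^{n-1}$.
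\item\label{c.flat} Flatness implies regularity: suppose $|\ub-h_e|\le\epsilon r^2$ in $B_r$ with $\epsilon\le\epsilon(n)$. Then $\Gamma(\ub)\cap B_{r/2}$ is an analytic graph within distance $C\sqrt\epsilon\, r$ of $e^\perp$, with curvature at most $C/r$. If $z$ is a point of this graph and $e'$ is the normal at $z$ pointing into $\{\ub>0\}$, then $|\ub(x)-h_{e'}(x-z)|\le C|x-z|^3/r$ in $B_r$. Here $C=C(n)$.
\item\label{c.global} Global solutions: these are convex, and their free boundaries have measure zero. If $\ub$ is global, $0\in\Gamma(\ub)$ and $|\Lambda(\ub)\cap B_1|\ge\delta$, then $|\ub-h_e|\le C(n,\delta)|x|^3$ in $B_1$ for some $e$.
\end{enumerate}

\begin{lemma}\label{l.measure}
Let $u$ and $\ub$ solve \eqref{OP} and \eqref{hOP} in $B_r$, with $\ub\le Nr^2$ and $|\sqrt u-\sqrt{\ub}|\le t$. Then $\Lambda(u)\triangle\Lambda(\ub)$ and $\Gamma(u)+B_t$ meet $B_{r/2}$ in measure at most $C(N)\,t\,r^{n-1}$.
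\end{lemma}

\begin{proof}
We may assume $t\le cr$. Let $x\in B_{r/2}$ belong to one of the two sets. Then $\ub(x)\le Ct^2$ by \eqref{growth}. If $\ub(x)=0$, then $x$ is within distance $t$ of $\overline{\{u>0\}}$. By \eqref{nondeg} there is a point within distance $Ct$ of $x$ where $u>t^2$, and hence $\ub>0$. So $x\in\{0<\ub\le Ct^2\}\cup(\Gamma(\ub)+B_{Ct})$, and \ref{c.measure} applies.
\end{proof}

\subsection{Flat scales}
For a solution with $0\in\Gamma(u)$, define its flatness by
\[
\omega(r):=\inf_{|e|=1}\,r^{-2}\sup_{B_r}|u-h_e| .
\]

\begin{lemma}\label{l.flat}
There are $\epsilon_0$ and $C$, depending only on $n$ and $\lambda$, with the following property. Let $u$ and $\ub$ solve \eqref{OP} and \eqref{hOP} in $B_r$. Suppose that $0\in\Gamma(u)$, $\omega(r)\le\epsilon_0$ and $|\sqrt u-\sqrt{\ub}|\le t\le\epsilon_0r$. Then \ref{c.flat} applies to $\ub$, we have $\dist(0,\Gamma(\ub))\le Ct$, and
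\begin{equation}\label{improve}
\omega(s)\le C\Big(\frac sr+\frac ts\Big)\qquad\text{for }t\le s\le r/2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\ub-h_e|\le4\epsilon_0r^2$ for some $e$, so \ref{c.flat} applies. Let $z$ be a point of $\Gamma(\ub)$ nearest to $0$. Then $|z|\le C\sqrt{\epsilon_0}\,r$.

If $\ub(0)>0$, then $-z=|z|e'$, and $t^2\ge\ub(0)\ge\frac12|z|^2-C|z|^3/r\ge\frac14|z|^2$. If $\ub(0)=0$, then $u\le t^2$ in $B_{|z|}$, and \eqref{nondeg} applies. In both cases $|z|\le Ct$.

In $B_s$ we now have $|u-\ub|\le Cts$ and $|h_{e'}(\cdot-z)-h_{e'}|\le Cts$. The expansion in \ref{c.flat} gives \eqref{improve}.
\end{proof}

\begin{lemma}\label{l.decay}
Let $u$ solve \eqref{OP} in $B_{8r_1}$, with $0\in\Gamma(u)$ and $\omega(r_1)\le\epsilon_0$. Then $\omega(s)\le C(s/r_1+s^{-1/4})$ for $1\le s\le r_1$. Consequently $\cB(0,r_1)\le C$.
\end{lemma}

\begin{proof}
By \eqref{weak} we can use Lemma \ref{l.flat} with $t=C\sqrt r$. Hence there are $\theta_0$ and $r_0$ such that $\omega(r)\le\epsilon_0$ implies $\omega(\theta_0r)\le\epsilon_0$ whenever $r_0\le r\le r_1$. So $\omega(r)\le\epsilon_0$ for all $r=\theta_0^jr_1\ge r_0$.

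Since $\omega\le C$ by \eqref{growth}, we may assume $C\le s\le r_1/C$. Choose $r$ of the above form within a factor $\theta_0$ of $\min(r_1,s^{3/2})$. Then \eqref{improve} gives the first claim.

Let $e$ be optimal for $\omega(s)$. In $B_{s/2}$ we have $u>0$ where $x\cdot e>C\sqrt{\omega(s)}\,s$. By \eqref{nondeg}, $u=0$ where $x\cdot e<-C\sqrt{\omega(s)}\,s$. Thus $\beta(0,s/2)\le C\sqrt{\omega(s)}$, and this is summable over dyadic $s$.
\end{proof}

\subsection{Thin scales}
The density of the contact set determines which kind of homogeneous solution $u$ is close to.

\begin{lemma}\label{l.dichotomy}
Let $0\in\Gamma(u)$.
\begin{enumerate}[label=(\roman*)]
\item For each $\sigma>0$ there are $\delta>0$ and a dyadic $N\ge32$ with the following property. If $r\ge N$, $u$ is a solution in $B_{Nr}$, and $|\Lambda(u)\cap B_{Nr}|\le\delta(Nr)^n$, then for some trace-free symmetric matrix $S$
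\begin{equation}\label{poly}
\big|u(x)-\tfrac1{2n}|x|^2-Sx\cdot x\big|\le\sigma r^2\quad\text{in }B_{2r}.
\end{equation}
\item For all $\delta,\epsilon>0$ there are $M$ and $\theta\le1$ with the following property. If $r\ge M$, $u$ is a solution in $B_{Mr}$, and $|\Lambda(u)\cap B_r|\ge\delta r^n$, then $\omega(\theta r)\le\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $r_j,N_j\to\infty$, that $u_j$ is a solution in $B_{N_jr_j}$, and that $0\in\Gamma(u_j)$. By \eqref{growth}, \eqref{nondeg} and \eqref{weak}, a subsequence of $r_j^{-2}u_j(r_j\,\cdot)$ converges locally uniformly to a global solution $\ub$ of \eqref{hOP} with $0\in\Gamma(\ub)$.

If (i) fails, take counterexamples with $\delta_j=N_j^{-n-1}$. By \eqref{nondeg}, the set $\Lambda(\ub)$ has empty interior, so it has measure zero. Then $\Delta\ub=1$, $\ub\ge0$ and $\ub(0)=0$. Hence $\ub$ is a homogeneous quadratic polynomial, a contradiction.

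For (ii), choose $\theta$ with $C(n,\delta)\theta\le\epsilon/2$, where the constant is that of \ref{c.global}. A sequence of counterexamples with $M\to\infty$ has a limit with $|\Lambda(\ub)\cap B_1|\ge\delta$, and this contradicts \ref{c.global}.
\end{proof}

We next show that a contact set of small density forces the quadratic part of $u$ to drift in a definite direction. Fix a smooth function $\zeta$ which vanishes on $[0,\frac14]$, equals one on $[1,\infty)$, and is strictly increasing in between. Define the trace-free matrices
\[
\Psi_r(x):=\zeta(|x|/r)\,\frac{x\otimes x-\frac1n|x|^2I}{|x|^{n+2}},\qquad A(r):=-\int u\,\Delta\Psi_r\,dx .
\]
The fraction is harmonic away from $0$, so $\Delta\Psi_r$ is supported in $\overline B_r\setminus B_{r/4}$. If $0\in\Gamma(u)$, then $|A(r)|\le C$ by \eqref{growth}.

\begin{lemma}\label{l.drift}
There is $\sigma=\sigma(n)>0$ with the following property. If $u$ solves \eqref{OP} in $B_{32r}$, $0\in\Gamma(u)$, $r\ge C$ and \eqref{poly} holds, then
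\[
|A(2r)|^2-|A(r)|^2\ge c\,r^{-n}|\Lambda(u)\cap(B_r\setminus B_{r/2})|-Cr^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\psi=\Psi_r-\Psi_{2r}$. It is supported in $\overline B_{2r}\setminus B_{r/4}$ and has integral zero. Hence a solution $\ub$ of \eqref{hOP} satisfies $-\int\ub\,\Delta\psi=\int_{\Lambda(\ub)}\psi$. Take $\ub$ from \eqref{weak} at radius $4r$. Then $|u-\ub|\le Cr^{3/2}$, and by Lemma \ref{l.measure} the two contact sets differ in $B_{2r}$ by measure at most $Cr^{n-1/2}$. Therefore
\begin{equation}\label{increment}
A(r)-A(2r)=\int_{\Lambda(u)}\psi\,dx+O(r^{-1/2}).
\end{equation}

Let $Y$ be a homogeneous harmonic quadratic polynomial, and let $\varrho$ be a function of $s=|x|$. Then $\Delta(\varrho Y)=s^{-n-3}(s^{n+3}\varrho')'\,Y$. For $\varrho=\zeta(s/r)s^{-n-2}$, the quantity $s^{n+3}\varrho'$ goes from $0$ to $-(n+2)$. Integrating in polar coordinates, we find that the polynomial in \eqref{poly} has $A\equiv c_nS$ with $c_n>0$. Thus
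\[
T:=A(r)+A(2r)=2c_nS+O(\sigma).
\]

At points of $\Lambda(u)$ in the support of $\psi$, \eqref{poly} gives $Sx\cdot x\le-\frac1{2n}|x|^2+\sigma r^2$. If $\sigma$ is small, then $Tx\cdot x\le-c|x|^2$ at these points. Since $T$ is trace-free, it follows that there
\[
-T:\psi\ge c\,\big(\zeta(|x|/r)-\zeta(|x|/2r)\big)|x|^{-n}.
\]
The right side is non-negative, and it is at least $cr^{-n}$ on $B_r\setminus B_{r/2}$. Now take the inner product of \eqref{increment} with $-T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.dini}]
Let $x^*$ be a point of $\Gamma(u)$ nearest to $x$, at distance $d$. Then $\beta(x,r)=0$ for $r\le d$, and $\beta(x,r)\le2^n\beta(x^*,2r)+Cd/r$ for $d<r\le R/4$. Since $\beta\le C$, we may always discard a bounded number of scales. So we may assume $x=0\in\Gamma(u)$.

Take $\sigma$ from Lemma \ref{l.drift}, and then $\delta$ and $N$ from Lemma \ref{l.dichotomy}(i). Take $M$ and $\theta$ from Lemma \ref{l.dichotomy}(ii) with $\epsilon=\epsilon_0$. We may assume that $M\ge N$ is large and dyadic. Let $r_1$ be the largest dyadic $r\in[M,R/M]$ with $|\Lambda(u)\cap B_r|\ge\delta r^n$. If there is none, let $r_1=M$.

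\emph{Scales below $r_1$.} Either $r_1=M$, or $\omega(\theta r_1)\le\epsilon_0$ and Lemma \ref{l.decay} applies. In both cases $\cB(0,r_1)\le C$.

\emph{Scales above $r_1$.} For dyadic $r$ with $r_1\le r\le R/(MN)$, the maximality of $r_1$ and Lemma \ref{l.dichotomy}(i) give \eqref{poly}. Sum the inequality of Lemma \ref{l.drift} over these $r$. The left side telescopes and $A$ is bounded, so
\[
\sum_r r^{-n}|\Lambda(u)\cap(B_r\setminus B_{r/2})|\le C .
\]
Split each $B_r$ into dyadic annuli and the ball $B_{r_1}$, and sum the resulting geometric series. This gives $\sum_r r^{-n}|\Lambda(u)\cap B_r|\le C$. Taking $H=\emptyset$, we conclude that $\sum_r\beta(0,r)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Apply Theorem \ref{t.dini} to $u$ in case (i), and to $\ub$, with $a=I$, in case (ii). Then $E\le C$ in Proposition \ref{p.transfer}. The measure estimate follows from Lemma \ref{l.measure} with $t=C$.
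\end{proof}

\section{Global Solutions}

In this section we prove Theorem \ref{t.global}. We use the theorem of Eberle, Figalli and Weiss \cite{EFW}: \emph{if $\ub\not\equiv0$ is a global solution of \eqref{hOP} and $\Lambda(\ub)$ has non-empty interior, then $\Lambda(\ub)$ is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.} Among these sets, only half-spaces have positive upper density at infinity. In that case $\ub=h_{e,s}$, by uniqueness for the Cauchy problem.

We also use the following fact. If $v$ is a bounded subsolution of $L$ in $\R^n$, then
\begin{equation}\label{mean}
\lim_{r\to\infty}\frac1{|B_r|}\int_{B_r}v\,dx=\sup v .
\end{equation}
Indeed, by the weak Harnack inequality, the mean of $\sup v-v$ over $B_r$ is at most $C$ times its infimum over $B_r$. In particular, a bounded non-negative subsolution which vanishes on a half-space is zero.

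\begin{proof}[Proof of Theorem \ref{t.global}]
(i) Let $R\to\infty$ in Theorem \ref{t.main} and pass to a subsequence.

(ii) Let $u_0$ and $u_1$ be two such solutions, and let $v=u_1-u_0$. Applying \eqref{mean} to $v_+$, $v_-$ and $|v|$ gives $\sup|v|=\sup v_++\sup v_-$. So $v$ has a sign. Applying \eqref{mean} again, we see that
\[
m(u):=\lim_{r\to\infty}\frac1{|B_r|}\int_{B_r}(u-u_0)\,dx
\]
is an order preserving isometry into $\R$. Its range is closed, because uniform limits of solutions are solutions.

To see that the range is an interval, suppose that $0<t<m(u_1)$. Solve \eqref{OP} in $B_R$ with boundary values $\min(u_0+t,u_1)$. By comparison, the solution satisfies
\[
0\le u-u_0\le t,\qquad 0\le u_1-u\le m(u_1)-t .
\]
A limit as $R\to\infty$ is a global solution with $m(u)=t$. Since $u_0$ was arbitrary, this proves (ii).

(iii) Take $\ub$ from (i) and let $\cC=\Lambda(\ub)$. By \eqref{nondeg}, for a suitable $C_1$,
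\[
\cC^-:=\{x:B_{C_1}(x)\subset\cC\}\subset\Lambda(u)\subset\{\ub\le C\}.
\]
Again by \eqref{nondeg}, we have $\ub\not\equiv0$, and $\cC^-\ne\emptyset$ if $\Lambda(u)$ contains a large enough ball. So $\cC$ is one of the sets listed above. For each of them $d_H(\cC,\cC^-)<\infty$, and there is an interior ball of a fixed radius at every boundary point.

We claim that $\inf\{\ub(x):\dist(x,\cC)=1\}>0$. Otherwise, translates of $\ub$ converge to a global solution which vanishes at $0$, has Laplacian one in $B_1$, and vanishes on some ball. By convexity it then vanishes on an open subset of $B_1$, which is impossible.

The claim and the convexity of $\ub$ show that $\{\ub\le C\}$ lies within a bounded distance of $\cC$. Thus $\Lambda(u)$ contains $\cC^-$ and is contained in a bounded neighborhood of the convex set $\cC$. Both distance bounds follow.

(iv) Existence follows from (i), with the uniform bound $|U_{e,s}-h_{e,s}\circ X|\le C$. Suppose that $u-h_{e,s}\circ X$ and $u'-h_{e,s'}\circ X$ are bounded, with $s\le s'$. By \eqref{nondeg}, $u'$ vanishes on a half-space. So $(u'-u)_+$ is a bounded subsolution which vanishes on a half-space, and hence $u'\le u$. This proves uniqueness and monotonicity.

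Continuity follows from uniqueness, the uniform bound and compactness. The translation rule follows from uniqueness and $X(\cdot+k)=X+k$.

Finally, suppose that $u\not\equiv0$ and that $\Lambda(u)$ has positive upper density. By Lemma \ref{l.measure}, so does $\Lambda(\ub)$. Hence $\ub=h_{e,s}$ for some $(e,s)$, and $u=U_{e,s}$.
\end{proof}

\section{The Free Boundary at the Scale of the Period}

It remains to prove Theorems \ref{t.local} and \ref{t.uniform}.

\begin{proof}[Proof of Theorem \ref{t.local}]
Take $y=0$, and let $\epsilon$ be a small multiple of $\epsilon_0$. Lemma \ref{l.dichotomy}(ii) gives $\omega(\theta R)\le\epsilon$. Let $\ub$ be given by Theorem \ref{t.main} at radius $\theta R$, and let $\Sigma=\Gamma(\ub)\cap B_{\theta R/4}$.

At each $x_0\in\Gamma(u)\cap B_{\epsilon\theta R}$, the flatness of $u$ at scale $\theta R/2$ is at most $C\epsilon\le\epsilon_0$. So Lemma \ref{l.flat} applies at $x_0$ with $t=C$. It shows that $\Sigma$ is analytic with curvature at most $C/R$, and that some $z\in\Sigma$ has $|z-x_0|\le C$.

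Conversely, take a point of $\Sigma\cap B_{\epsilon\theta R}$, and move a large fixed distance along the normal in each direction. By \ref{c.flat} and \eqref{nondeg}, we reach a point where $u>0$ and a point where $u=0$. There is a point of $\Gamma(u)$ between them.

Let $e$ be the normal to $\Sigma$ at $z$, and let $s=z\cdot e$. By \ref{c.flat}, $|\ub-h_{e,s}|\le C$ in $B_{3R^{1/3}}(x_0)$. Hence $v:=|u-U_{e,s}|\le C$ in $B_{2R^{1/3}}(x_0)$. The function $v$ is a subsolution, and by \eqref{nondeg} it vanishes in $\{x\cdot e<s-C\}\cap B_{R^{1/3}}(x_0)$. The weak Harnack inequality therefore gives
\[
\sup_{B_{r/4}(x_0)}v\le(1-c)\sup_{B_r(x_0)}v\qquad\text{for }C\le r\le R^{1/3}.
\]
Iterating this proves the estimate.
\end{proof}

\subsection{The regularity criterion}
Below the period we need the usual small scale regularity theorem. We include the argument in order to track the constants.

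\begin{lemma}\label{l.small}
Let $a$ be Lipschitz. There are $\epsilon_*(n,\lambda)>0$ and $r_*(a)>0$ with the following property. Let $u$ solve \eqref{OP} in $B_1(x_0)$, with $x_0\in\Gamma(u)$. Suppose that for some $r_1\le r_*$ we have $|u-h|\le\epsilon_*r_1^2$ in $B_{r_1}(x_0)$, where $h$ is a half-space solution for the matrix $a(x_0)$ with $x_0\in\Gamma(h)$. Then $x_0$ is regular, and $\Lambda(u)\cap B_\rho(x_0)$ is the region below a $C^{1,1/5}$ graph of norm at most $1/\rho$, where $\rho=\rho(a,r_1)>0$.
\end{lemma}

\begin{proof}
Center at any free boundary point close to $x_0$, and change variables so that $a(0)=I$. Then $\omega(cr_1)\le\epsilon_0$. For small $r$, \eqref{growth} and the gradient estimate give $|\nabla u|\le Cr$ in $B_r$.

Let $v\in H^1_0(B_r)$ solve $\Delta v=\nabla\cdot((a-I)\nabla u)$. Then $|v|\le Cr^3$ and $\Delta(u+v)=\one_{\{u>0\}}$. By Lemma \ref{l.near}, we can use Lemma \ref{l.flat} with $t=Cr^{3/2}$. As in Lemma \ref{l.decay}, the bound $\omega\le\epsilon_0$ persists along a geometric sequence of scales tending to zero. Taking $r$ comparable to $s^{4/5}$ in \eqref{improve}, we get $\omega(s)\le C(r_1)s^{1/5}$.

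Summing over dyadic scales, we find that at every free boundary point $x$ near $x_0$ there is a half-space solution $h^x$ with $|u-h^x|\le C(r_1)|\cdot-x|^{2+1/5}$. Comparing these expansions at two points shows that their normals are $C^{1/5}$ in $x$. By the expansion and \eqref{nondeg}, $u>0$ in a cone of fixed size at $x$, and $u=0$ in the opposite cone. Hence $\Lambda(u)$ is the region below a Lipschitz graph whose normal at $x$ is that of $h^x$.
\end{proof}

\begin{proof}[Proof of the equivalence in Theorem \ref{t.uniform}]
Assume (a). Each $U_{e,s}$ satisfies \eqref{reg} at each of its free boundary points, with $\delta=|B_1|/4$ and $R$ large. By (a), its blow-ups at such a point vanish on a half-space, so they are half-space solutions. This is (b).

Assume (b), and suppose that (a) fails for some $\delta$. Then there are counterexamples $u_j$, at points $x_j$, with $M_j\to\infty$ and $\rho_j\to0$. After lattice translations we may assume that $x_j\to x$. By Theorems \ref{t.local} and \ref{t.global}(iv), a subsequence of $u_j$ converges locally uniformly to some $U_{e,s}$. By \eqref{nondeg}, $x\in\Gamma(U_{e,s})$.

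Since $x$ is regular, $U_{e,s}$ satisfies the hypothesis of Lemma \ref{l.small} at $x$, with $\epsilon_*/2$ in place of $\epsilon_*$, for some $r_1\le r_*$. For large $j$ the lemma then applies to $u_j$ at $x_j$ with the same $r_1$. This contradicts $\rho_j\to0$.
\end{proof}

\subsection{Examples}
We finish the proof of Theorem \ref{t.uniform} by treating the three classes of coefficients.

\emph{Case 1: $\|a-I\|_\infty$ is small.} We may take $\lambda=\frac12$. Let $U=U_{e,s}$, and center at a point of $\Gamma(U)$. By compactness and scaling, for every $r>0$ there is a solution $\ub$ of \eqref{hOP} with $|\sqrt U-\sqrt{\ub}|\le\epsilon r$ in $B_r$, where $\epsilon\to0$ as $\|a-I\|_\infty\to0$. By \eqref{improve}, for suitable dimensional $\theta$ and $\epsilon$, the bound $\omega(r)\le\min(\epsilon_0,\epsilon_*/2)$ passes from $r$ to $\theta r$. It holds for large $r$, hence for arbitrarily small $r$. Lemma \ref{l.small} shows that the point is regular.

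\emph{Case 2: $a=a(x_1)$ is smooth.} By uniqueness, the translation rule of Theorem \ref{t.global}(iv) holds for every $k\perp e_1$. If $e=\pm e_1$, then $U=U_{e,s}$ depends only on $x_1$. By the maximum principle $\Lambda(U)$ is a half-space, so there are no singular points.

Otherwise, after a rotation fixing $e_1$, we have $\partial_2U\ge0$ and $\partial_jU=0$ for $j\ge3$. The function $\partial_2U$ is $L$-harmonic in $\{U>0\}$. It is positive there by the strong maximum principle, since every line parallel to $e_2$ meets $\Lambda(U)$.

We now use the directional monotonicity argument of \cite{Caf98}. Fix $x_0\in\Gamma(U)$. Since $U\in C^{1,1}_{\rm loc}$ \cite{Frehse}, the function $L\partial_1U=-\nabla\cdot(a'\nabla U)$ is bounded in $\{U>0\}\cap B_2(x_0)$. So for a large constant $C_1$ and any $N$, the functions
\[
v:=N\partial_2U\pm\partial_1U-C_1U
\]
satisfy $Lv\le-1$ in that set, and they vanish on $\Lambda(U)$. Choose $c>0$ such that $L(c|x-z|^2)\le1$ whenever $|x-z|\le1$. By Dini's theorem, $v\ge-c$ in $B_2(x_0)$ for large $N$. For $z\in B_1(x_0)$, the minimum principle for $v+c|x-z|^2$ in $\{U>0\}\cap B_1(z)$ then gives $v(z)\ge0$.

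Thus $U$ is monotone near $x_0$ in an open cone of directions. Every blow-up at $x_0$ vanishes on a cone, and is therefore a half-space solution.

\emph{Case 3: \eqref{inclusion} holds.} We work in the coordinates of \eqref{inclusion}. For $k\in\Z^n$ and a solution $u$, let $D_k=B_{1/3}(k)$ and $m_k=\min_{\partial D_k}u$. The complement of $\bigcup_kD_k$ is connected, and $\frac12I\le a\le2I$ within distance $\frac1{12}$ of it. Applying \eqref{growth} along a chain of balls, we find $C_0=C_0(n)\ge1$ such that
\begin{equation}\label{chain}
\max_{\partial D_k}u\le C_0(m_{k'}+1)\qquad\text{if }|k-k'|\le1 .
\end{equation}

We claim that $D_k$ contains a component of $\Lambda(u)$ whenever $0<m_k\le2C_0$. Let $\tau\in H^1_0(D_k)$ solve $-L\tau=1$. Testing with functions supported in $B_{1/8}(k)$ gives
\[
\int\tau=\max_{\varphi\in H_0^1(D_k)}\int\big(2\varphi-a\nabla\varphi\cdot\nabla\varphi\big)\ge\frac{c(n)}\kappa .
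\]
If $u>0$ in $D_k$, then $u+\tau$ is $L$-harmonic there, so $\tau\le C_0(2C_0+1)$ by \eqref{chain}. This is impossible for small $\kappa$. Since $u>0$ on $\partial D_k$, the claim follows.

Now assume \eqref{reg}. By the proof of Theorem \ref{t.local}, near each point of $\Sigma\cap B_{R/M}(y)$ there is a lattice path of bounded length from a site with $m_k=0$ to a site with $m_k>1$. By \eqref{chain}, the first site on this path with $m_k>1$ has $m_k\le2C_0$. This gives at least $cR^{n-1}$ distinct components.

Finally, fix $e$. By continuity there is $s_0$ for which $U_{e,s_0}$ has $m_0=1$, and then $\Lambda(U_{e,s_0})$ meets $D_0$. For $s\le s_0$ we have $U_{e,s}\ge1$ on $\partial D_0$. For very negative $s$ we have $U_{e,s}>0$ in all of $D_0$. Let $s_*$ be the least $s$ for which $\Lambda(U_{e,s})$ meets $D_0$.

If $\Lambda(U_{e,s_*})\cap D_0$ contained a ball, then by \eqref{nondeg} the solution $U_{e,s}$ would vanish at its center for $s$ slightly less than $s_*$. So this non-empty set has empty interior. By \eqref{nondeg}, every regular point is a limit of interior points of the contact set. Hence all points of $\Lambda(U_{e,s_*})\cap D_0$ are singular. \qed

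\begin{thebibliography}{99}

\bibitem{AF} F. Abedin and W. M. Feldman, \emph{Quantitative convergence of the ``bulk'' free boundary in an oscillatory obstacle problem}, Interfaces Free Bound. \textbf{26}; arXiv:2208.04923 (2022).

\bibitem{AF2} F. Abedin and W. M. Feldman, \emph{Regularity of two-phase free boundary minimizers in periodic media}, arXiv:2505.16757 (2025).

\bibitem{AK} G. Aleksanyan and T. Kuusi, \emph{Quantitative homogenization for the obstacle problem and its free boundary}, Arch. Ration. Mech. Anal. \textbf{248} (2024); arXiv:2112.10879.

\bibitem{ASW} J. Andersson, H. Shahgholian, and G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. \textbf{296} (2010), 251--270.

\bibitem{Aronson} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. \textbf{73} (1967), 890--896.

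\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 245--250.

\bibitem{BC} A. L. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. \textbf{152} (1993), 19--28.

\bibitem{BH} I. Blank and Z. Hao, \emph{The mean value theorem and basic properties of the obstacle problem for divergence form elliptic operators}, Comm. Anal. Geom. \textbf{23} (2015), 129--158.

\bibitem{Caf81} L. A. Caffarelli, \emph{A remark on the Hausdorff measure of a free boundary, and the convergence of coincidence sets}, Boll. Un. Mat. Ital. A (5) \textbf{18} (1981), 109--113.

\bibitem{Caf98} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

\bibitem{CdlL} L. A. Caffarelli and R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. \textbf{54} (2001), 1403--1441.

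\bibitem{CL} L. A. Caffarelli and Y. Y. Li, \emph{A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 97--120.

\bibitem{CR} M. Codegone and J.-F. Rodrigues, \emph{Convergence of the coincidence set in the homogenization of the obstacle problem}, Ann. Fac. Sci. Toulouse Math. (5) \textbf{3} (1981), 275--285.

\bibitem{CV} C. Conca and M. Vanninathan, \emph{Homogenization of periodic structures via Bloch decomposition}, SIAM J. Appl. Math. \textbf{57} (1997), 1639--1659.

\bibitem{EFW} S. Eberle, A. Figalli, and G. S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. (2) \textbf{201} (2025), 167--224.

\bibitem{Feldman} W. M. Feldman, \emph{Large scale regularity of almost minimizers of the one-phase problem in periodic media}, arXiv:2207.12289 (2022).

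\bibitem{Frehse} J. Frehse, \emph{On the regularity of the solution of a second order variational inequality}, Boll. Un. Mat. Ital. (4) \textbf{6} (1972), 312--315.

\bibitem{KM} I. C. Kim and A. Mellet, \emph{Homogenization of a Hele-Shaw problem in periodic and random media}, Arch. Ration. Mech. Anal. \textbf{194} (2009), 507--530.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 373--391.

\bibitem{MOV} J. Mateu, J. Orobitg, and J. Verdera, \emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings}, J. Math. Pures Appl. (9) \textbf{91} (2009), 402--431.

\bibitem{Monneau} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. \textbf{13} (2003), 359--389.

\bibitem{MS} J. Moser and M. Struwe, \emph{On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus}, Bol. Soc. Brasil. Mat. (N.S.) \textbf{23} (1992), 1--20.

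\bibitem{PSU} A. Petrosyan, H. Shahgholian, and N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Graduate Studies in Mathematics, vol. 136, American Mathematical Society, 2012.

\bibitem{Zhikov} V. V. Zhikov, \emph{Spectral approach to asymptotic diffusion problems}, Differential Equations \textbf{25} (1989), 33--39.

\end{thebibliography}

\end{document}
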